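\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

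\title{Anisotropic soap films without tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider partitions of a domain in $\R^3$ into four chambers that minimize a surface energy $\int F(\nu)\,d\Ha$. We show that minimizers need not have tangent cones, so that Taylor's structure theorem for soap films does not extend to elliptic integrands. For an open set of uniformly elliptic integrands, which contains analytic ones arbitrarily close to area, no blow-up at a point where the four chambers meet is a cone. Every solution of the tetrahedral Plateau problem has such a point. We also derive the law by which the junction rotates as the scale decreases.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation of the problem and main results}
We are concerned with the singularities of minimizers of the energy
\begin{equation}\label{energy}
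\cF(\cE,A):=\int_{\Sigma\cap A}F(\nu)\,d\Ha=\frac12\sum_{i=1}^4\int_{\partial^*E_i\cap A}F(\nu_i)\,d\Ha .
\end{equation}
Here $\cE=(E_1,\dots,E_4)$ is a partition of an open set $U\subset\R^3$ into sets of locally finite perimeter, called chambers. The outer normal of $E_i$ is $\nu_i$, the interface is $\Sigma=U\cap\bigcup_i\partial^*E_i$, and $\nu$ is a unit normal to $\Sigma$. The integrand $F$ is positively one-homogeneous and is always assumed to satisfy the following hypothesis.
\begin{itemize}
\item[(H)] $F=1+\e g$ on $\Sp$, where $0\le\e\le\frac1{10}$ and $g$ is an even function with $\|g\|_{C^2(\Sp)}\le1$.
\end{itemize}
Thus $F$ is a norm with $D^2F(\nu)\ge\frac45$ on $\nu^\perp$ for $\nu\in\Sp$, and $\e=0$ corresponds to area. We write $\|\cE-\cE'\|_A$ for the volume of the set of points of $A$ that $\cE$ and $\cE'$ assign to different chambers.

\begin{definition}
Let $\Lambda\ge0$. A partition $\cE$ is an \emph{$(F,\Lambda)$-minimizer} in $U$ if
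\[
\cF(\cE,B)\le\cF(\cE',B)+\Lambda\|\cE-\cE'\|_B
\]
whenever $B\Subset U$ is a ball and $\cE'=\cE$ outside a compact subset of $B$. If $\Lambda=0$, we call it an \emph{$F$-minimizer}.
\end{definition}

The constant $\Lambda$ is the usual way of allowing for pressures or volume constraints. Set
\[
K_i:=\{x\in U:|E_i\cap B_r(x)|>0\text{ for all }r>0\},\qquad K:=\bigcup_{i<k}K_i\cap K_k .
\]
We call $K$ the \emph{film} of $\cE$, and the points of $K_1\cap K_2\cap K_3\cap K_4$ its \emph{quadruple points}. A \emph{blow-up} of $\cE$ at $x_0$ is an $L^1_{loc}$ limit of $(\cE-x_0)/r_j$ with $r_j\to0$. Blow-downs are defined with $r_j\to\infty$. A partition or a set is a \emph{cone} if it is invariant under all dilations about the origin.

The model quadruple point is the vertex of the tetrahedral partition $\cT=(T_1,\dots,T_4)$. Let $p_1,\dots,p_4$ be the vectors $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$ multiplied by $-1/\sqrt8$, and let
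\[
T_i:=\{x:\ x\cdot p_i>x\cdot p_k\text{ for all }k\ne i\}.
\]
The film of $\cT$ consists of six planar sectors, or faces, of opening angle $\alpha:=\arccos(-\frac13)$. When $\e=0$, Taylor's theorem \cite{T1} says that near a quadruple point a minimizing film is a $C^{1}$ diffeomorphic image of this cone. Our first result shows that an arbitrarily small anisotropy can destroy this picture at every quadruple point.

\begin{theorem}\label{thm:main}
There exist $\e_0>0$ and a nonempty open set $\cG$ in the unit ball of the space of even $C^2$ functions on $\Sp$ such that the following holds for $g\in\cG$ and $0<\e<\e_0$.
\begin{enumerate}[label={\alph*)}]
\item Let $x_0$ be a quadruple point of an $(F,\Lambda)$-minimizer $\cE$. Then no blow-up of $\cE$ at $x_0$ is a cone, and no local Hausdorff limit of $(K-x_0)/r_j$ with $r_j\to0$ is a cone. There are uncountably many blow-ups at $x_0$.
\item The energy $\cF(\cdot,B_2)$ attains its minimum among the partitions of $\R^3$ that agree with $\cT$ outside $B_1$. Every solution has a quadruple point in $B_{1/4}$, and its film is an $F$-minimal set in $B_1$ in the sense of Almgren.
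\item There is an $F$-minimizer in $\R^3$ that has neither a conical blow-up at the origin nor a conical blow-down.
\end{enumerate}
\end{theorem}

\begin{rmk}
Almgren's notion is recalled in Lemma \ref{lem:almgren}. Since $\cG$ is open, it contains even polynomials. So $F$ can be taken real analytic away from the origin and as close to area as we wish in any $C^k(\Sp)$. It does not depend on the position, and it is the same for all interfaces.
\end{rmk}

The obstruction is a torque. Let $q\in O(3)$. On each face $f$ of $q\cT$ choose a positively oriented orthonormal frame $(b_f,c_f,\nu_f)$, with $b_f$ along the bisector of the face and $\nu_f$ normal to it. Define
\begin{equation}\label{Omega}
\Omega_g(q):=\sum_f\Big[\big(\nabla g(\nu_f)\cdot c_f\big)\,b_f+\big(\nabla g(\nu_f)\cdot b_f\big)\,c_f\Big]\in\R^3,
\end{equation}
where $\nabla g$ is the gradient on the sphere. Since $g$ is even, each term is unchanged when $(c_f,\nu_f)$ is replaced by $(-c_f,-\nu_f)$. The set $\cG$ consists of functions for which $\Omega_g$ has no zero. Our second result holds for every $g$. It says that the junction is almost tetrahedral at all small scales, and turns with an angular velocity proportional to $\e\Omega_g$ in the variable $t=\log(1/r)$.

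\begin{theorem}\label{thm:law}
For every $\delta>0$ there is $\e_1>0$ with the following property. Assume {\rm(H)} with $\e\le\e_1$, and let $x_0$ be a quadruple point of an $F$-minimizer $\cE$. Then $x_0$ is isolated among the quadruple points, and there is a $C^1$ curve $q:[t_0,\infty)\to O(3)$ such that
\begin{equation}\label{law1}
\|e^t(\cE-x_0)-q(t)\cT\|_{B_1}\le\delta\qquad\text{for all }t\ge t_0 .
\end{equation}
Its angular velocity $w$, defined by $\dot q(t)x=w(t)\times q(t)x$, satisfies
\begin{equation}\label{law2}
\int_I\big|w(t)-\kappa\e\,\Omega_g(q(t))\big|^2dt\le\delta^2\big(1+\e^2|I|\big),\qquad\kappa:=\frac{\sin\alpha}{4\alpha},
\end{equation}
for every bounded interval $I\subset[t_0,\infty)$.
\end{theorem}

\begin{rmk}
Estimate \eqref{law2} identifies $w$ in the mean over long ranges of scales. We do not claim this at each single scale. It is enough to show that, for $g\in\cG$, the blow-ups at a quadruple point differ from each other by an amount that does not tend to zero with $\e$; see Corollary \ref{cor:size}.
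\end{rmk}

\subsection{Earlier work and plan of the paper}
Almgren \cite{Alm} proved that minimal sets for elliptic integrands are regular almost everywhere. Existence for the anisotropic Plateau problem is known in great generality; see \cite{HP,DDG}. The singularities of two-dimensional films in $\R^3$ were determined by Taylor for area \cite{T1} and for ellipsoidal integrands \cite{T2}. Other proofs and extensions are due to David \cite{D1,D2} and to Colombo, Edelen and Spolaor \cite{CES}. These works on singularities start from tangent cones, which the monotonicity formula provides. Allard \cite{All} showed that this formula characterizes area up to a linear change of variables.

As far as we know, it has remained open whether blow-ups of anisotropic minimal sets must nevertheless be cones, and whether Taylor's theorem holds for elliptic integrands, even those close to area. Theorem \ref{thm:main} answers both questions in the negative. It does not concern minimizing boundaries of a single set. For smooth uniformly elliptic integrands these are smooth in $\R^3$ \cite{ASS}, and can be singular in $\R^4$ \cite{Mor}. The closest negative results that we know are for isotropic problems. White \cite{W} constructed a minimizing harmonic map into a smooth nonanalytic target whose tangent maps are homogeneous but not unique. Kol\'a\v r \cite{Ko} constructed stationary rectifiable varifolds in $\R^4$, with nonconstant real multiplicity, whose tangent varifolds are nonunique or nonconical.

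Our approach is adapted from Geng's study \cite{G} of half-plane minimizers of an Allen--Cahn system, another problem without a monotonicity formula. Geng applies monotonicity only to the limiting partition problem and concludes that all limits are cones. The flux of the stress-energy tensor is then computed twice, once from the conservation law and once from the convergence of the energy measures. This gives an algebraic equation for the limit cone, which in \cite{G} has only one solution. We follow both steps, with $\e\to0$ in place of the sharp-interface limit and with rotations in place of translations. The resulting equation is $\Omega_g(q)=0$, and we show that it may have no solution at all.

Several tools are classical. The stress tensor of an anisotropic interface goes back to Herring \cite{He} and to Hoffman and Cahn \cite{HC}. Lemma \ref{lem:density} is a form of the infiltration lemma; see \cite{Le} and \cite[Chapter 30]{Mag}. Proposition \ref{prop:exist} uses the paired calibration of Lawlor and Morgan \cite{LM} and the degree argument behind the Knaster--Kuratowski--Mazurkiewicz lemma.

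Section \ref{sec:prelim} collects density estimates and compactness. Section \ref{sec:limit} identifies the isotropic limits at quadruple points and shows that such points occur. In Section \ref{sec:nocone} we compute the flux, construct $g$ with $\Omega_g\neq0$ everywhere, and prove Theorem \ref{thm:main}. Theorem \ref{thm:law} is proved in Section \ref{sec:law}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}\itemsep3pt
\item $B_r(x)$ is an open ball and $B_r=B_r(0)$. The letters $c,C$ in estimates denote positive universal constants.
\item $\Sigma_{ik}:=\partial^*E_i\cap\partial^*E_k$. Up to $\Ha$-null sets, $\partial^*E_i$ is the disjoint union of the $\Sigma_{ik}$ with $k\ne i$, and $\nu_k=-\nu_i$ on $\Sigma_{ik}$. We refer to \cite{AFP,Mag} for this and other standard facts on sets of finite perimeter.
\item The sets $K_i$ are relatively closed and cover $U$. Hence each component of $U\setminus K$ lies in one chamber, up to a null set.
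\item The vectors $p_i$ satisfy
\begin{equation}\label{pi}
|p_i-p_k|=1\ \ (i\ne k),\qquad\sum_ip_i=0,\qquad\sum_ip_i\otimes p_i=\tfrac12\,\mathrm{Id}.
\end{equation}
For the partition $q\cT$ one has $\nu_i=q(p_k-p_i)$ on $\Sigma_{ik}$.
\item $DF$ is the Euclidean gradient of $F$, so that
\begin{equation}\label{DF}
DF(\nu)=F(\nu)\nu+\e\nabla g(\nu)\qquad\text{for }\nu\in\Sp .
\end{equation}
\end{itemize}

\subsection{Basic properties of minimizing partitions}
If $\varphi$ is a $C^1$ diffeomorphism, the energy of $\varphi(\Sigma)$ is $\int_\Sigma F((\operatorname{cof}D\varphi)\nu)\,d\Ha$. Differentiating along $\varphi=\mathrm{id}+sX$, we find that an $F$-minimizer in a ball $B$ satisfies
\begin{equation}\label{firstvar}
\int_\Sigma\Big(F(\nu)\dv X-\nu\cdot DX\,DF(\nu)\Big)\,d\Ha=0\qquad\text{for all }X\in C^1_c(B;\R^3).
\end{equation}
In other words, the stress tensor $F(\nu)\mathrm{Id}-\nu\otimes DF(\nu)$, viewed as a measure on $\Sigma$, is divergence free.

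\begin{lemma}\label{lem:density}
Let $\cE$ be an $(F,\Lambda)$-minimizer in $U$, and let $B_r(x)\Subset U$ with $\Lambda r\le c$. Then $\Ha(\Sigma\cap B_r(x))\le Cr^2$. If $x\in K_i$, then $|E_i\cap B_r(x)|\ge cr^3$.
\end{lemma}

\begin{proof}
The first bound follows by assigning all of $B_s(x)$ to $E_1$ and letting $s\uparrow r$.

For the second, set $v(s):=|E_i\cap B_s(x)|>0$. For almost every $s<r$, choose $k\ne i$ for which $\Sigma_{ik}\cap B_s(x)$ has the largest area, and transfer $E_i\cap B_s(x)$ to $E_k$. This removes $\Sigma_{ik}\cap B_s(x)$. The other interfaces in the ball keep their energy, because all interfaces have the same integrand. The new interface on the sphere has area at most $v'(s)$. Therefore
\[
\tfrac3{10}\Ha(\partial^*E_i\cap B_s(x))\le\tfrac{11}{10}v'(s)+\Lambda v(s).
\]
The isoperimetric inequality gives $v^{2/3}\le Cv'+C\Lambda r\,v^{2/3}$. If $\Lambda r$ is small, then $(v^{1/3})'\ge c$, and we integrate.
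\end{proof}

By the lemma, each point of $K$ lies in the essential boundary of a chamber. Federer's theorem then gives $\Ha(K\setminus\Sigma)=0$. Also $\Sigma\subset K$, and $K$ is the support in $U$ of the area measure of $\Sigma$.

\begin{lemma}\label{lem:compact}
Let $\cE^j$ be $(F_j,\Lambda_j)$-minimizers in $B_{R_j}$, where $R_j\to R\in(0,\infty]$ and $\Lambda_j\to0$. Assume either that $F_j=F$ for all $j$, or that $\e_j\to0$ and $F=|\cdot|$. Then a subsequence converges in $L^1_{loc}(B_R)$ to an $F$-minimizer $\cE$, and $K_i^j\to K_i$, $K^j\to K$ in the local Hausdorff sense in $B_R$. In the second case, moreover,
\begin{equation}\label{resh}
\int_{\partial^*E_i^j}\Phi(x,\nu_i^j)\,d\Ha\to\int_{\partial^*E_i}\Phi(x,\nu_i)\,d\Ha\qquad\text{for all }\Phi\in C_c(B_R\times\Sp).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:density} and compactness in $BV$, a subsequence converges to a partition $\cE$. We may assume that, for almost every $r<R$, the traces converge in $L^1(\partial B_r)$ and $\partial B_r$ meets all the interfaces in null sets. Fix such an $r$, and let $\cE'=\cE$ outside a compact subset of $B_r$. Comparing $\cE^j$ with the partition equal to $\cE'$ in $B_r$ and to $\cE^j$ outside, and using lower semicontinuity, we get
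\[
\cF(\cE,B_r)\le\liminf_j\cF_j(\cE^j,B_r)\le\limsup_j\cF_j(\cE^j,B_r)\le\cF(\cE',B_r).
\]
Hence $\cE$ is a minimizer, and the choice $\cE'=\cE$ shows that the energies converge. If $\e_j\to0$, the sum of the four perimeters in $B_r$ converges. Each perimeter is lower semicontinuous, so each converges. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} gives \eqref{resh}.

The volume bound in Lemma \ref{lem:density} passes to the limit. So limits in $B_R$ of points of $K_i^j$ lie in $K_i$, and likewise for $K$. Conversely, a ball that misses $K_i^j$ for infinitely many $j$ misses $K_i$. A ball that misses $K^j$ for infinitely many $j$ lies in one chamber of each of these partitions, and hence misses $K$.
\end{proof}

The next fact is well known for minimizing clusters; see \cite{Alm,CES}.

\begin{lemma}\label{lem:almgren}
The film of an $F$-minimizer in $U$ is $F$-minimal in the sense of Almgren. That is, if $\varphi:\R^3\to\R^3$ is Lipschitz, $W=\{x:\varphi(x)\ne x\}$, and $W\cup\varphi(W)\Subset B$ for a ball $B\Subset U$, then
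\[
\int_{K\cap W}F(\nu)\,d\Ha\le\int_{\varphi(K\cap W)}F(\nu)\,d\Ha .
\]
\end{lemma}

\begin{proof}
Let $u_i$ be the integer multiplicity of the push-forward under $\varphi$ of the three-dimensional current $E_i\cap B$. Push-forward commutes with the boundary operator. So $u_i$ is locally constant in $B$ off the compact rectifiable set $S:=\varphi(K\cap\overline B)$, and $\sum_iu_i$ is constant in $B$. Near $\partial B$ we have $u_i=\mathbf 1_{E_i}$, so this constant is $1$.

Assign each point of $B$ to the first index $i$ with $u_i>0$. This defines a partition that agrees with $\cE$ near $\partial B$ and whose chambers have essential boundary in $B$ contained in $S$. As $\Ha(S)<\infty$, it is an admissible competitor. Thus $\int_{K\cap B}F\le\int_{S\cap B}F$. The claim follows from $S\cap B\subset\varphi(K\cap W)\cup((K\cap B)\setminus W)$.
\end{proof}

\section{Classification of isotropic limits}\label{sec:limit}

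We use the following part of Taylor's theorem \cite{T1}; see also \cite{D1}. Let $K\subset\R^3$ be a nonempty closed cone that is minimal for area in the sense of Almgren and is the support of its area measure. Then $K$ is a plane, a union of three half-planes meeting at $120^\circ$, or a rotated copy of the film of $\cT$.

\begin{proposition}\label{prop:limit}
Let $\cE$ be an area minimizer in $\R^3$ with a quadruple point at the origin. Then $\cE=q\cT$ for some $q\in O(3)$.
\end{proposition}

\begin{proof}
Suppose first that $\cE$ is a cone. Then $\R^3\setminus K$ has at least four components. By Lemma \ref{lem:almgren} and Taylor's classification, $K$ is tetrahedral, and the four components are the four chambers. Every permutation of the $T_i$ is induced by an element of $O(3)$, so $\cE=q\cT$.

In general, \eqref{firstvar} says that $\Sigma$ is a stationary varifold. The ratio $\theta(r):=r^{-2}\Ha(\Sigma\cap B_r)$ therefore satisfies the monotonicity formula \cite[\S17]{Si}
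\[
\theta(r)-\theta(s)=\int_{\Sigma\cap(B_r\setminus B_s)}\frac{(x\cdot\nu)^2}{|x|^4}\,d\Ha,\qquad 0<s<r.
\]
If $\theta$ is constant, then $x\cdot D\mathbf 1_{E_i}=0$ for each $i$, and $\cE$ is a cone. By Lemma \ref{lem:density}, $\theta$ is bounded. By Lemma \ref{lem:compact}, blow-ups and blow-downs of $\cE$ at the origin are area minimizers with a quadruple point there, and their ratios are constant, equal to $\theta(0+)$ and $\theta(\infty)$ respectively. So both are tetrahedral cones, and $\theta(0+)=\theta(\infty)$. Hence $\theta$ is constant and $\cE$ is itself a cone.
\end{proof}

\begin{proposition}\label{prop:exist}
There are universal $\delta_*,\e_*>0$ such that, for $\e\le\e_*$, every $F$-minimizer in $B_1$ with $\|\cE-\cT\|_{B_1}\le\delta_*$ has a quadruple point in $B_{1/4}$. This applies to every minimizer of $\cF(\cdot,B_2)$ among the partitions that agree with $\cT$ outside $B_1$.
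\end{proposition}

\begin{proof}
Set $d_i(x):=\dist(x,T_i)$. If $x\cdot p_i\ge x\cdot p_k$, then $d_i(x)\le d_k(x)$, as one sees by applying the reflection that exchanges $T_i$ and $T_k$ to a nearest point of $\overline{T_k}$. Using \eqref{pi}, we obtain for $x\ne0$
\[
4\,x\cdot\sum_id_i(x)p_i=\sum_{i<k}\big(d_i(x)-d_k(x)\big)\,x\cdot(p_i-p_k)<0 .
\]
The inequality is strict because of the pair of indices at which $x\cdot p_i$ is largest and smallest.

Let $\cE^j$ be $F_j$-minimizers in $B_1$ with $\e_j\to0$ and $\cE^j\to\cT$. By Lemma \ref{lem:compact}, the functions $d^j_i:=\dist(\cdot,K_i^j)$ converge to $d_i$ uniformly on $\overline{B_{1/4}}$. For large $j$ the field $\sum_id_i^jp_i$ points strictly inward on $\partial B_{1/4}$, so it vanishes at some $x\in B_{1/4}$. The only linear relation among the $p_i$ is $\sum_i p_i=0$, so the four numbers $d_i^j(x)$ are equal. One of them is zero. Hence $x$ is a quadruple point, which proves the first assertion.

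For the second it suffices to show that the constrained minimizers converge to $\cT$ as $\e\to0$. Any limit $\cE$ agrees with $\cT$ outside $B_1$ and has no more area than $\cT$ in $B_2$. The quantity
\[
\sum_ip_i\cdot D\mathbf 1_{E_i}(B_2)=\sum_{i<k}\int_{\Sigma_{ik}\cap B_2}\nu_i\cdot(p_k-p_i)\,d\Ha
\]
is the same for $\cE$ and $\cT$, and for $\cT$ it equals the area. Hence $\nu_i=p_k-p_i$ almost everywhere on $\Sigma_{ik}$. It follows that $p_l\cdot D\mathbf 1_{E_i}\le0$ for $l\ne i$.

Given $k\ne i$, take $l\notin\{i,k\}$. The half-space $\{x\cdot p_k>x\cdot p_i\}$ is a union of lines parallel to $p_l$. On almost every such line $\mathbf 1_{E_i}$ is monotone and vanishes outside $B_1$, so it vanishes identically. Thus $E_i\subset T_i$ up to null sets for all $i$, and $\cE=\cT$.
\end{proof}

\section{Nonexistence of conical blow-ups}\label{sec:nocone}

\subsection{The flux of angular momentum}
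Fix the cutoff functions
\[
\zeta(x):=\tfrac16(1-|x|^2)_+^3,\qquad\chi(x):=(1-|x|^2)_+^2,\qquad\text{so that }\nabla\zeta=-\chi x .
\]
As functions of $r=|x|$, they satisfy $\int_0^1\zeta r\,dr=\frac1{48}$ and $\int_0^1\chi r^3dr=\frac1{24}$. Set $\lambda:=\alpha/12$. For a partition of $B_2$ define
\begin{align*}
\cJ(\cE)&:=\int_\Sigma\chi\,F(\nu)\,(x\cdot\nu)\;x\times\nu\,d\Ha,\\
\cN_g(\cE)&:=\int_\Sigma\Big(\zeta\,\nabla g(\nu)-\chi\,\big(x\cdot\nabla g(\nu)\big)x\Big)\times\nu\,d\Ha .
\end{align*}
Both integrands are even in $\nu$. Note that $\cJ$ vanishes on every cone.

\begin{lemma}\label{lem:flux}
If $\cE$ is an $F$-minimizer in $B_2$, then
\begin{equation}\label{flux}
\cJ(\cE)=\e\,\cN_g(\cE).
\end{equation}
For every even $g\in C^1(\Sp)$ and every $q\in O(3)$,
\begin{equation}\label{fluxT}
\cN_g(q\cT)=\lambda\kappa\,\Omega_g(q).
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{firstvar} with $X=\zeta\,\xi\times x$, where $\xi\in\R^3$. We have $\dv X=0$, and for any vector $z$,
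\[
\nu\cdot DX\,z=\xi\cdot\Big[\big(\zeta z-\chi\,(x\cdot z)x\big)\times\nu\Big].
\]
Inserting $z=DF(\nu)$ from \eqref{DF} gives \eqref{flux}.

On a face of $q\cT$ with frame $(b,c,\nu)$, write $x=r\omega$ with $\omega=\cos\vartheta\,b+\sin\vartheta\,c$ and $|\vartheta|<\alpha/2$. The vector $G=\nabla g(\nu)$ is constant and tangent to the face. The face contributes
\[
\frac1{48}\int_{-\alpha/2}^{\alpha/2}\big(G-2(G\cdot\omega)\omega\big)\times\nu\,d\vartheta=\frac{\sin\alpha}{48}\big((G\cdot c)c-(G\cdot b)b\big)\times\nu .
\]
Since $c\times\nu=b$, $b\times\nu=-c$ and $\lambda\kappa=\frac{\sin\alpha}{48}$, summation over the faces gives \eqref{fluxT}.
\end{proof}

We measure the orientation of a junction by the weighted barycenters of its chambers. Set
\[
m_i(\cE):=\int_{E_i}\chi\,x\,dx=-\int_{\partial^*E_i}\zeta\,\nu_i\,d\Ha,\qquad M(\cE):=\sum_im_i(\cE)\otimes p_i .
\]
By \eqref{pi},
\begin{equation}\label{MT}
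m_i(q\cT)=\frac\alpha{48}\sum_{k\ne i}q(p_i-p_k)=\lambda\,qp_i,\qquad M(q\cT)=\frac\lambda2\,q .
\end{equation}
When $M=M(\cE)$ is invertible, let $q(\cE):=(MM^T)^{-1/2}M\in O(3)$ be its polar factor. It depends smoothly on $M$. The matrix $Mq(\cE)^T$ is symmetric, which means that
\begin{equation}\label{polar}
\sum_im_i(\cE)\times q(\cE)p_i=0 .
\end{equation}

\begin{proposition}\label{prop:close}
For every $\delta>0$ there are $\bar\e>0$ and $R>2$ with the following property. Assume {\rm(H)} with $\e\le\bar\e$, and let $\cE$ be an $F$-minimizer in $B_R$ with a quadruple point at the origin. Then $\cE$ has no quadruple point on $\partial B_1$, the matrix $M(\cE)$ is invertible, and $q=q(\cE)$ satisfies
\begin{gather}
\|\cE-q\cT\|_{B_1}+\sum_i|m_i(\cE)-\lambda qp_i|\le\delta,\label{close1}\\
\sum_{i<k}\int_{\Sigma_{ik}}\chi\,|\nu_i-q(p_k-p_i)|^2\,d\Ha\le\delta^2,\label{close2}\\
|\cN_g(\cE)-\lambda\kappa\,\Omega_g(q)|\le\delta .\label{close3}
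\end{gather}
\end{proposition}

\begin{proof}
Suppose that $\cE^j$ are counterexamples with $\e_j\to0$ and $R_j\to\infty$. Passing to a subsequence, we have $g_j\to g$ in $C^1$. By Lemma \ref{lem:compact} and Proposition \ref{prop:limit}, we may also assume that $\cE^j\to q_\infty\cT$. The limit has no quadruple point on $\partial B_1$, so neither has $\cE^j$ for large $j$. By \eqref{MT}, $M(\cE^j)$ is eventually invertible, $q(\cE^j)\to q_\infty$, and the left side of \eqref{close1} tends to zero.

The left side of \eqref{close2} equals
\[
\sum_i\int_{\partial^*E_i}\chi\,(1+2\nu_i\cdot qp_i)\,d\Ha .
\]
By \eqref{resh} it converges to its value on $q_\infty\cT$, which is zero. Finally, \eqref{resh} and \eqref{fluxT} give $\cN_{g_j}(\cE^j)\to\lambda\kappa\,\Omega_g(q_\infty)$, while $\Omega_{g_j}(q(\cE^j))\to\Omega_g(q_\infty)$. So all the conclusions hold for large $j$, a contradiction.
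\end{proof}

\subsection{An anisotropy whose torque never vanishes}

\begin{proposition}\label{prop:g}
There is an even $g\in C^\infty(\Sp)$ such that $\Omega_g(q)\ne0$ for all $q\in O(3)$.
\end{proposition}

\begin{proof}
The vector $\Omega_g(q)$ depends only on the film of $q\cT$, so it suffices to consider $q\in SO(3)$. We take
\[
g=g_0+\eta g_1+\eta^2g_2,\qquad g_0(\nu)=\tfrac14\nu_3^4,
\]
with $\eta>0$ small. In this proof, numerical subscripts on vectors denote coordinates. The zeros of $\Omega_{g_0}$ form circles, and $g_1,g_2$ will be chosen to remove them at second order in $\eta$.

We identify the horizontal plane $e_3^\perp$ with $\mathbb C$, so that $e_3\times\xi=\ii\xi$, and denote its real inner product by $\langle\cdot,\cdot\rangle$. We write $\Omega_g=\Omega_g'+\sigma_ge_3$ with $\Omega'_g$ horizontal. For horizontal $\xi$, let $R_\xi$ be the rotation about $\xi$ through the angle $|\xi|$, so that $R_\xi x=x+\xi\times x+O(|\xi|^2|x|)$.

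\smallskip
\emph{Step 1. The torque of $g_0$.}
Frames for the six faces of $\cT$ are
\begin{equation}\label{frames}
b=\pm e_i,\qquad c=\frac{e_k\pm e_j}{\sqrt2},\qquad\nu=\frac{e_k\mp e_j}{\sqrt2},
\end{equation}
where $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. Set $a:=q^{-1}e_3$. Then
\[
q^{-1}\Omega_{g_0}(q)=\sum(\nu\cdot a)^3\big[(c\cdot a)b+(b\cdot a)c\big],
\]
with the sum taken over \eqref{frames}. The two faces with a given $(i,j,k)$ contribute
\[
a_ja_k(a_j^2-a_k^2)\,e_i+\tfrac12a_ia_k(a_k^2+3a_j^2)\,e_j-\tfrac12a_ia_j(a_j^2+3a_k^2)\,e_k .
\]
After summation, the coefficient of $e_i$ is $\frac32a_ja_k(a_j^2-a_k^2)$. With $P(a):=\frac14(a_1^4+a_2^4+a_3^4)$ on $\Sp$, this says
\begin{equation}\label{g0}
\Omega_{g_0}(q)=\tfrac32\,\big(q\nabla P(a)\big)\times e_3 .
\end{equation}
In particular $\sigma_{g_0}\equiv0$.

The zero set $Z$ of $\Omega_{g_0}$ consists of those $q$ for which $a$ is a critical point of $P$, that is, all nonzero coordinates of $a$ have the same modulus. Multiplying $q$ on the right by a rotational symmetry of the film of $\cT$, we reduce to the three cases
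\[
a=(0,0,1),\qquad a=\pm\tfrac1{\sqrt3}(1,1,1),\qquad a=\tfrac1{\sqrt2}(0,1,1).
\]
The Hessian of $P$ on the sphere is the restriction to $a^\perp$ of the quadratic form $\operatorname{diag}(3a_i^2)-4P(a)\mathrm{Id}$. In the first two cases it is $-\mathrm{Id}$ and $\frac23\mathrm{Id}$. In the third it has the eigenvalues $-\frac12$ and $1$, in the directions $e_1$ and $e_3-e_2$. Let $H$ be this Hessian, transported to $e_3^\perp$ by $q$. Replacing $q$ by $R_\xi q$ changes $a$ by $q^{-1}(\ii\xi)$ to first order. So for $q\in Z$,
\begin{equation}\label{A}
\Omega'_{g_0}(R_\xi q)=A\xi+O(|\xi|^2),\qquad A\xi:=-\tfrac32\,\ii\,H(\ii\xi),
\end{equation}
and $A=A(q)$ is invertible.

\smallskip
\emph{Step 2. Reduction to $Z$.}
For $q\in Z$ let $N(q)$ be the gradient at $\xi=0$ of $\xi\mapsto\sigma_{g_1}(R_\xi q)$. We claim that it suffices to find smooth even $g_1,g_2$ such that
\begin{equation}\label{goal}
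\sigma_{g_1}=0\quad\text{and}\quad D:=\langle N,A^{-1}\Omega'_{g_1}\rangle-\sigma_{g_2}\ne0\qquad\text{at every point of }Z .
\end{equation}
Indeed, suppose that $\Omega_g$ has a zero for a sequence $\eta\to0$. These zeros approach $Z$, so they can be written as $R_\xi q$ with $q\in Z$ and horizontal $\xi\to0$. The horizontal part of the equation reads
\[
A\xi+\eta\,\Omega'_{g_1}(q)=O(|\xi|^2+\eta^2),
\]
whence $\xi=-\eta A^{-1}\Omega'_{g_1}(q)+O(\eta^2)$. Since $\sigma_{g_0}\equiv0$, the vertical part becomes
\[
0=\eta\langle N(q),\xi\rangle+\eta^2\sigma_{g_2}(q)+O(\eta^3)=-\eta^2D(q)+O(\eta^3).
\]
This contradicts \eqref{goal}, because $Z$ is compact.

For $q\in Z$, orient the normals of $q\cT$ so that $\nu_3\ge0$. By \eqref{frames}, their heights $\nu_3$ in the three cases belong to
\[
\{0,1/\sqrt2\},\qquad\{0,\sqrt{2/3}\},\qquad\{0,1/2,1\}.
\]
We let $g_1=g_2=0$ near the equator, so that faces with horizontal normal contribute nothing. The remaining heights are distinct. Hence we may prescribe $g_1,g_2$ independently near the three parallels and near the north pole, and then extend them smoothly and evenly.

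\smallskip
\emph{Step 3. The first two cases.}
Here there are $k$ faces with normals at height $s$, where $(k,s)=(4,1/\sqrt2)$ or $(3,\sqrt{2/3})$. Their longitudes $\phi$ are equally spaced. With $\rho=\sqrt{1-s^2}$, write
\[
\nu=\rho e^{\ii\phi}+se_3,\qquad\bt=\ii e^{\ii\phi},\qquad\bn=-se^{\ii\phi}+\rho e_3 .
\]
The frame $(\bt,\bn,\nu)$ is positively oriented. For all these faces $b$ is horizontal if $k=4$, and $c$ is horizontal if $k=3$. So, up to a common sign, their terms in \eqref{Omega} are
\begin{equation}\label{term}
(\nabla g\cdot\bn)\bt+(\nabla g\cdot\bt)\bn .
\end{equation}
This remains true for $R_\xi q$ if we let the frame rotate rigidly. The common sign will cancel in $D$, and we drop it.

Let $m=k-1$, and let $y$ be the latitude measured from the parallel $\{\nu_3=s\}$. Near this parallel set
\[
g_1=\frac{\rho}{ms}\sin m\phi+y\cos m\phi,\qquad g_2=0 .
\]
On the parallel, $\nabla g_1\cdot\bt=s^{-1}\cos m\phi$ and $\nabla g_1\cdot\bn=\cos m\phi$. Hence \eqref{term} has horizontal part $(\ii-1)e^{\ii\phi}\cos m\phi$ and vertical part $\frac\rho s\cos m\phi$.

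For any positively oriented frame, $e_3\times\nu=\bn_3\bt-\bt_3\bn$. So the vertical part of \eqref{term} is always
\[
\partial_\phi g_1(\nu)+2(\nabla g_1\cdot\bn)\,\bt_3 .
\]
Write $\xi=(\xi'+\ii\xi'')e^{\ii\phi}$. Then $\xi\times\nu=-s\xi'\bt-\xi''\bn$. To first order, $R_\xi$ therefore changes $\phi$ by $-s\xi'/\rho$ and $y$ by $-\xi''$, and it changes $\bt_3$ from $0$ to $\xi'$. The vertical part changes by
\[
m(\xi'+\xi'')\sin m\phi+2\xi'\cos m\phi=\big\langle\big(2\cos m\phi+(1+\ii)m\sin m\phi\big)e^{\ii\phi},\xi\big\rangle .
\]
The number $z:=\frac k2e^{\ii k\phi}$ is the same for the $k$ faces. Since $k\ge3$, summation over them gives
\[
\sum\cos m\phi=0,\qquad\sum e^{\ii\phi}\cos m\phi=z,\qquad\sum e^{\ii\phi}\sin m\phi=-\ii z .
\]
We conclude that
\[
\sigma_{g_1}=0,\qquad\Omega'_{g_1}=(\ii-1)z,\qquad N=(2+m-\ii m)z,
\]
and $\langle N,\Omega'_{g_1}\rangle=-(2+2m)|z|^2=-k^3/2$. In both cases $A$ is a nonzero multiple of the identity, so \eqref{goal} holds.

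\smallskip
\emph{Step 4. The third case.}
One face has normal $e_3$. Its frame is $(b_0,c_0,e_3)$, with $b_0=-qe_1$ and $c_0=q(e_3-e_2)/\sqrt2$. We write horizontal vectors as pairs in the basis $(b_0,c_0)$. By \eqref{A}, $A=\operatorname{diag}(\frac32,-\frac34)$. Let $e_1=(u,v)$, so that $e_2=(-v,u)$ and $u^2+v^2=1$, and let $\xi=(\xi',\xi'')$.

By \eqref{frames}, the four normals at height $\frac12$ have horizontal parts $(X,Y)=(\pm\frac1{\sqrt2},\pm\frac12)$, with all four choices of signs, and their frames satisfy $2b_3c_3=-2XY$. For these normals
\[
\nu_1=uX+vY,\qquad\nu_2=-vX+uY,\qquad(\xi\times\nu)_3=\xi'Y-\xi''X .
\]
If $\nabla g=Q\,\nabla\nu_3$ at such a normal, the vertical part of its term in \eqref{Omega} is $2b_3c_3Q$. When $Q$ is a quadratic form in $(X,Y)$, the identity $X^2Y^2=\frac18$ gives
\begin{equation}\label{coef}
\sum_{\text{four faces}}2b_3c_3\,Q(X,Y)=-\big(\text{coefficient of $XY$ in }Q\big).
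\end{equation}

Now set
\begin{align*}
g_1&=\nu_1,& g_2&=0&&\text{near the north pole},\\
g_1&=\tfrac12\nu_2(\nu_3-\tfrac12)^2,& g_2&=(\nu_1\nu_2-\nu_1^2)(\nu_3-\tfrac12)&&\text{near }\{\nu_3=\tfrac12\}.
\end{align*}
At $q$ only the polar face contributes to $\Omega_{g_1}$, so $\sigma_{g_1}=0$ and $\Omega'_{g_1}=(v,u)$.

At $R_\xi q$ the term of the polar face is orthogonal to its normal $e_3-\ii\xi+O(|\xi|^2)$. To first order its vertical part is therefore $\langle(v,u),\ii\xi\rangle=u\xi'-v\xi''$. For the other four faces, \eqref{coef} with $Q=\nu_2(\xi'Y-\xi''X)$ gives the first-order contribution $v\xi'+u\xi''$. Hence $N=(u+v,u-v)$, and
\[
\langle N,A^{-1}\Omega'_{g_1}\rangle=\tfrac23v(u+v)-\tfrac43u(u-v)=-\tfrac13-(u^2-v^2)+2uv .
\]
Finally, \eqref{coef} with $Q=\nu_1\nu_2-\nu_1^2$ gives $\sigma_{g_2}=-(u^2-v^2)+2uv$. Thus $D=-\frac13$, and \eqref{goal} holds in this case too.
\end{proof}

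\begin{rmk}
For $g=\frac12\nu_3^2$, the pair of faces in Step 1 contributes $a_ia_ke_j-a_ia_je_k$, and the cyclic sum is zero. By linearity and rotation, $\Omega_g\equiv0$ for every quadratic form $g$. This agrees with the ellipsoidal case \cite{T2}, where a linear change of variables produces a three-parameter family of tetrahedral cones.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $g\mapsto\Omega_g$ is linear and continuous from $C^1$ to $C^0$. By Proposition \ref{prop:g}, there is $\gamma>0$ such that the open set
\[
\cG:=\Big\{g\text{ even}:\ \|g\|_{C^2}<1,\ \min_{O(3)}|\Omega_g|>\gamma\Big\}
\]
is nonempty. Let $\bar\e$ be given by Proposition \ref{prop:close} with $\delta=\lambda\kappa\gamma$, and set $\e_0:=\min\{\bar\e,\e_*,\frac1{10}\}$. Fix $g\in\cG$ and $0<\e<\e_0$.

Let $\mathcal C$ be an $F$-minimizer in $\R^3$ with a quadruple point at the origin. By \eqref{close3}, $\cN_g(\mathcal C)\ne0$. By \eqref{flux}, $\cJ(\mathcal C)\ne0$. So $\mathcal C$ is not a cone. Its film is not a cone either. Otherwise each component of the complement of the film would be a cone, and so would each chamber, up to a null set.

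The partition $(\cE-x_0)/r$ is an $(F,\Lambda r)$-minimizer. By Lemma \ref{lem:compact}, blow-ups at a quadruple point exist, each is such a partition $\mathcal C$, and each Hausdorff limit of the rescaled films is the film of a blow-up. The dilates of a blow-up are again blow-ups, and they form a continuous nonconstant curve in $L^1_{loc}$. This proves a).

Existence in b) follows from compactness in $BV$ and the lower semicontinuity of \eqref{energy}. The other assertions are Proposition \ref{prop:exist} and Lemma \ref{lem:almgren}.

For c), take a blow-up at the quadruple point found in b). Its own blow-ups and blow-downs at the origin are $F$-minimizers in $\R^3$ with a quadruple point there, so none is a cone.
\end{proof}

\section{Asymptotic behavior near a quadruple point}\label{sec:law}

In this section $g$ is any function allowed by (H), and $x_0$ is a quadruple point of an $F$-minimizer $\cE$. Fix a small $\delta>0$, take $\bar\e$ and $R$ from Proposition \ref{prop:close}, and assume $\e\le\min\{\bar\e,\delta\}$. For $t$ larger than some $t_0$, that proposition applies to
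\[
\cE_t:=e^t(\cE-x_0).
\]
We denote its chambers and interface by $E_{t,i}$ and $\Sigma_t$, and set
\[
m_i(t):=m_i(\cE_t),\qquad q(t):=q(\cE_t),\qquad V(t):=\Big(\int_{\Sigma_t}\chi\,(x\cdot\nu)^2\,d\Ha\Big)^{1/2}.
\]
The quantity $V$ measures the failure of $\cE_t$ to be a cone. We first show that it is of order $\e$ on average.

\begin{lemma}\label{lem:V}
For every bounded interval $I\subset[t_0,\infty)$,
\[
\int_IV^2\,dt\le C(1+\e^2|I|).
\]
\end{lemma}

\begin{proof}
Let $\Theta(t):=\int_{\Sigma_t}\zeta F(\nu)\,d\Ha$. By Lemma \ref{lem:density}, $0\le\Theta\le C$. A change of variables, followed by \eqref{firstvar} with $X=\zeta x$, gives
\[
\dot\Theta=\int_{\Sigma_t}(2\zeta+x\cdot\nabla\zeta)F(\nu)\,d\Ha=-\int_{\Sigma_t}\chi\,(x\cdot\nu)\big(x\cdot DF(\nu)\big)\,d\Ha .
\]
By \eqref{DF} and the Cauchy--Schwarz inequality,
\[
\dot\Theta\le-\tfrac9{10}V^2+C\e V\le-\tfrac12V^2+C\e^2 .
\]
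Integration over $I$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:w}
The curve $q$ is $C^1$. If $\delta$ is smaller than a universal constant, its angular velocity satisfies
\[
|w-\kappa\e\,\Omega_g(q)|\le C\delta(\e+V).
\]
\end{lemma}

\begin{proof}
Since $\chi x$ is $C^1$ with compact support, $m_i$ is $C^1$, and hence so is $q$. A change of variables and the divergence theorem give
\[
\dot m_i=\int_{\partial^*E_{t,i}}\chi\,(x\cdot\nu_i)\,x\,d\Ha .
\]
Differentiating \eqref{polar}, we get
\begin{equation}\label{diff}
\sum_i\dot m_i\times qp_i+\sum_im_i\times(w\times qp_i)=0 .
\end{equation}
Let $\Sigma_{ik}$ denote the interfaces of $\cE_t$. By \eqref{close2}, the Cauchy--Schwarz inequality and $|F(\nu)-1|\le\delta$, the first sum is
\[
\sum_{i<k}\int_{\Sigma_{ik}}\chi\,(x\cdot\nu_i)\;x\times q(p_i-p_k)\,d\Ha=-\cJ(\cE_t)+O(\delta V).
\]
By \eqref{close1} and \eqref{pi}, the second sum is
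\[
\lambda\sum_i\big(|p_i|^2w-(w\cdot qp_i)\,qp_i\big)+O(\delta|w|)=\lambda w+O(\delta|w|).
\]
By \eqref{flux} and \eqref{close3}, $\cJ(\cE_t)=\lambda\kappa\e\,\Omega_g(q)+O(\delta\e)$. So \eqref{diff} gives
\[
|w-\kappa\e\,\Omega_g(q)|\le C\delta(\e+V+|w|).
\]
Since $|w|\le|w-\kappa\e\Omega_g(q)|+C\e$, the last term can be absorbed when $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
For $t\ge t_0$, the partition $\cE_t$ has no quadruple point on $\partial B_1$. Hence $x_0$ is isolated among the quadruple points. Estimate \eqref{law1} is contained in \eqref{close1}. Lemmas \ref{lem:V} and \ref{lem:w} give \eqref{law2} with $C\delta^2$ in place of $\delta^2$. As $\delta$ is arbitrary, the theorem follows.
\end{proof}

\begin{corol}\label{cor:size}
There are $d_0,\e_2>0$ such that, for $g\in\cG$ and $0<\e<\e_2$, an $F$-minimizer has at each quadruple point two blow-ups $\mathcal C,\mathcal C'$ with $\|\mathcal C-\mathcal C'\|_{B_1}\ge d_0$.
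\end{corol}

\begin{proof}
Let $d$ be the diameter of the set of blow-ups with respect to $\|\cdot\|_{B_1}$, and apply Theorem \ref{thm:law} with a small $\delta$. By Lemma \ref{lem:compact}, there is $t_1$ such that $\|\cE_t-\cE_{t_1}\|_{B_1}\le d+\delta$ for all $t\ge t_1$. Put $q_1=q(t_1)$. By \eqref{law1} and \eqref{MT},
\[
|q(t)-q_1|\le C(d+\delta)\qquad\text{for }t\ge t_1 .
\]
Choose a unit vector $x$ with $q_1x\perp\Omega_g(q_1)$, and average the identity $\dot qx=w\times qx$ over $[t_1,t_1+L]$. The map $\Omega_g$ is Lipschitz with a universal constant, so \eqref{law2} yields
\[
\kappa\e\gamma\le|\kappa\e\,\Omega_g(q_1)\times q_1x|\le\frac2L+\delta\Big(\frac1L+\e^2\Big)^{1/2}+C\e(d+\delta).
\]
Letting $L\to\infty$ gives $\kappa\gamma\le C(d+\delta)$. For $\delta$ small in terms of $\gamma$, this bounds $d$ from below independently of $\e$.
\end{proof}

\end{document}
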